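# Monodromy of holomorphic $\mathfrak{sl}_2$-systems and holomorphic curves in quotients of complex Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which representations of a closed surface group into $\mathrm{SL}_2(\mathbb C)$ are monodromies of holomorphic connections on a trivial bundle. It follows that, for a torsion-free cocompact lattice $\Gamma$, every continuous map from a closed oriented surface of genus at least two to $\mathrm{SL}_2(\mathbb C)/\Gamma$ is homotopic to a holomorphic curve. We also construct compact holomorphic curves with Zariski dense monodromy in higher rank: in a compact quotient of $\mathrm{SL}_n(\mathbb C)$ for every $n$, and in every lattice quotient of $\mathrm{SO}_n(\mathbb C)$ for odd $n\ge5$.

## 1. Introduction

Let $G$ be a complex linear algebraic group with Lie algebra $\mathfrak g$. A *system* is a pair $(X,A)$, where $X$ is a compact connected Riemann surface and $A\in H^0(X,K_X)\otimes\mathfrak g$. A solution $Y:\widetilde X\to G$ of $dY=AY$ satisfies $Y(\gamma x)=Y(x)\rho(\gamma)^{-1}$ for a representation $\rho:\pi_1X\to G$, called the *monodromy*. If $\Gamma<G$ is discrete, holomorphic maps $X\to G/\Gamma$ correspond to solutions with monodromy in $\Gamma$.

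Fix a closed oriented surface $S$ of genus $g\ge2$. Call $\rho:\pi_1S\to \mathrm{SL}_2(\mathbb C)$ *realizable* if it is the monodromy of a system for some complex structure on $S$ compatible with the orientation. This property is invariant under conjugation and under the mapping class group $\mathrm{Mod}(S)$.

Ghys asked which representations are realizable (see [CDHL]). His motivation was the question, also raised by Huckleberry and Winkelmann, whether compact quotients of $\mathrm{SL}_2(\mathbb C)$ contain curves of genus at least two [Gh, HW].

### Previous results

On irreducible systems the monodromy map is a local biholomorphism in genus two [CDHL], and generically so in every genus [BD, MT]. Biswas, Dumitrescu, Heller and Heller realized certain Fuchsian representations [BDHH1]. They then realized a family of symmetric real representations and obtained the first curve of higher genus in a compact quotient [BDHH2].

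The strongest result so far is due to Lin and Marković [LM]. They proved that every *discrete faithful* representation is realizable, on a set of Riemann surfaces dense in the moduli space $\mathcal M_g$. Using the Kahn–Marković surface subgroups, they deduced that every compact quotient of $\mathrm{SL}_2(\mathbb C)$ receives curves of every sufficiently large genus.

### New results

A representation is *elementary* if it has a finite orbit in $\mathbb H^3\cup\partial\mathbb H^3$. For a homomorphism $p:\pi_1S\to\mathbb C$ and a symplectic basis $a_i,b_i$ of $H_1(S,\mathbb Z)$, put
$$\operatorname{vol}(p)=\sum_i\operatorname{Im}\big(\overline{p(a_i)}\,p(b_i)\big).$$
We say that $p$ satisfies *Haupt's conditions* if $\operatorname{vol}(p)>0$ and, when the image of $p$ is a lattice $L$, also $\operatorname{vol}(p)\ge2\operatorname{area}(\mathbb C/L)$.

**Theorem A.** *A representation $\rho:\pi_1S\to\mathrm{SL}_2(\mathbb C)$ is realizable if and only if one of the following holds.*

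1. *$\rho$ is non-elementary.*
2. *$\rho$ is conjugate to $\left(\begin{smallmatrix}\chi&*\\0&\chi^{-1}\end{smallmatrix}\right)$ with $|\chi|\not\equiv1$.*
3. *$\rho$ is conjugate to $\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)$, where $p=0$ or $p$ satisfies Haupt's conditions.*

*In case 1, the Riemann surfaces on which $\rho$ is realized are dense in $\mathcal M_g$.*

Thus the only irreducible representations that are not realizable are the unitary ones and those that preserve a pair of lines.

**Corollary B.** *Let $\Gamma<\mathrm{SL}_2(\mathbb C)$ be a cocompact lattice, and let $g\ge2$ be arbitrary.*

(a) *If $\Gamma$ is torsion-free, every continuous map $S\to\mathrm{SL}_2(\mathbb C)/\Gamma$ is homotopic to a map that is holomorphic for some complex structure on $S$. For general $\Gamma$, this holds exactly when the image of $\pi_1S$ in $\Gamma$ is trivial, infinite abelian, or non-elementary.*

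(b) *The Riemann surfaces admitting a generically injective holomorphic immersion into $\mathrm{SL}_2(\mathbb C)/\Gamma$ are dense in $\mathcal M_g$.*

For a simple group $G$, systems of genus $g$ depend on $(g-1)(3+\dim G)$ parameters modulo conjugation, while the character variety has dimension $2(g-1)\dim G$. In higher rank, prescribing the monodromy is therefore an overdetermined problem. To my knowledge, no compact curve with Zariski dense monodromy was known in any lattice quotient of a simple complex group of rank at least two.

**Theorem C.** *There is a holomorphic map from a compact Riemann surface to $G/\Gamma$ whose monodromy is Zariski dense in $G$ in each of the following cases.*

(a) *$G=\mathrm{SL}_n(\mathbb C)$ with any $n\ge2$, and $\Gamma$ is the cocompact lattice defined in Section 6.*

(b) *$G=\mathrm{SO}_n(\mathbb C)$ with $n\ge5$ odd, and $\Gamma$ is any lattice.*

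### Methods

For non-elementary representations we follow the outline of [LM]: move $\rho$ to infinity by mapping classes, and compare with WKB asymptotics such as those in Mochizuki's appendix to [BDHH1]. There are two new points. Schottky pants decompositions replace discreteness and faithfulness. Local uniformization of a valuation replaces non-abelian Hodge theory and the estimates on Hitchin's metric.

Reducible representations are realized near a maximally degenerate curve. For Theorem C, a similar degeneration produces a special second-order equation. We then apply an Euler transform, the analytic form of Katz's middle convolution (compare [DR]).

## 2. The obstructions

Let $\rho$ be the monodromy of an $\mathfrak{sl}_2$-system $(X,A)$, and suppose that $\rho$ is elementary. Then either $\rho$ is conjugate into $\mathrm{SU}(2)$, or a subgroup of finite index preserves a line.

If $\rho$ takes values in $\mathrm{SU}(2)$, the subharmonic function $\operatorname{tr}(YY^*)$ descends to $X$. It is therefore constant. Its Laplacian is a multiple of $|dY|^2$, so $Y$ is constant and $\rho$ is trivial.

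In the other case, the trivial bundle on a finite cover of $X$ has a parallel line subbundle. This subbundle has degree zero, so the corresponding map to $\mathbb P^1$ is constant. After a constant conjugation,
$$A=\begin{pmatrix}\omega&\omega'\\0&-\omega\end{pmatrix}.$$
If the diagonal character is not unitary, we are in case 2. If it is unitary, the harmonic function $\operatorname{Re}\int\omega$ is single-valued, so $\omega=0$. Then $\rho$ is unipotent, and $p$ is a constant multiple of the period homomorphism of $\omega'$.

By Haupt's theorem [Ha, Ka], a nonzero $p$ is the period homomorphism of a holomorphic 1-form for some complex structure if and only if it satisfies Haupt's conditions. This proves necessity in Theorem A, and sufficiency in case 3.

## 3. Non-elementary representations

### 3.1 Results used

Let $\mathcal X$ be the $\mathrm{SL}_2(\mathbb C)$ character variety of $S$. It is an irreducible affine variety of dimension $d=6g-6$. Let $\mathcal{MF}$ be the space of measured foliations and $i(\cdot,\cdot)$ the intersection number.

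**(F1)** [GKM, Part A], corrected in genus two in [LF]. A non-elementary representation into $\mathrm{SL}_2(\mathbb C)$ admits a pants decomposition in which every pants group maps isomorphically onto a Schottky group. (The exceptions found in [LF] do not lift to $\mathrm{SL}_2(\mathbb C)$.)

**(F2)** [FLP, HM]. The action of $\mathrm{Mod}(S)$ on projective measured foliations is minimal. The map sending a holomorphic quadratic differential $\varphi$ to the foliation $|\operatorname{Re}\sqrt\varphi|$ is continuous and open.

**(F3)** [MS1, MS2]. The functions $t_m=\prod_{c\subset m}\operatorname{tr}\rho(c)$ form a basis of $\mathbb C[\mathcal X]$. Here $m$ ranges over multicurves, including the empty one, and parallel components are allowed. Call $\lambda\in\mathcal{MF}$ *strict* if $m\mapsto i(\lambda,m)$ is injective. Strict foliations have full measure, so they are dense. For strict $\lambda$, put
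$$\deg_\lambda\Big(\sum a_mt_m\Big)=\max\{i(\lambda,m):a_m\ne0\}.$$
Then $-\deg_\lambda$ extends to a valuation of $\mathbb C(\mathcal X)$ of rational rank $d$.

**(F4)** [ELS, Proposition 2.8]. Let $v$ be a real valuation of rational rank $d$ on a function field of transcendence degree $d$ over $\mathbb C$. Then $v$ is centered at a closed point $o$ of some smooth model $W$, and there are algebraic local coordinates $z_1,\dots,z_d$ at $o$ whose values are linearly independent over $\mathbb Q$.

### 3.2 Moving the representation to infinity

**Lemma 3.1.** *Let $\rho$ be non-elementary and $\lambda$ strict. There are $\rho_k$ in the $\mathrm{Mod}(S)$-orbit of $\rho$, and $R_k\to\infty$, such that*
$$R_k^{-1}\log|\operatorname{tr}\rho_k(c)|\longrightarrow i(\lambda,c)$$
*for every essential simple closed curve $c$.*

*Proof.* Take the decomposition in (F1). Let $T$ be the product of the Dehn twists in its cuffs. Let $\nu\in\mathcal{MF}$ be the sum of the cuffs, each weighted by the logarithm of its spectral radius under $\rho$. We claim that
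$$\frac1n\log|\operatorname{tr}\rho(T^nc)|\longrightarrow i(\nu,c)\qquad\text{if }i(\nu,c)>0.\tag{3.1}$$

Give $S$ a hyperbolic metric and make the cuffs geodesic. One period of the axis of $c$ crosses lifts $\ell_1,\dots,\ell_r$ of cuffs, in this order. For suitable generators $a_j$ of their stabilizers, $T^nc$ is conjugate to $a_1^n\cdots a_r^nc$. Put $a_{r+1}=ca_1c^{-1}$.

Let $\mu_j$ be the eigenvalue of $\rho(a_j)$ with $|\mu_j|>1$, and let $E_j$ be its spectral projection. Then
$$\operatorname{tr}\rho(T^nc)=(\mu_1\cdots\mu_r)^n\big(\operatorname{tr}(E_1\cdots E_r\rho(c))+o(1)\big).$$
The leading coefficient vanishes only if, for some $j$, the attracting line of $\rho(a_{j+1})$ is the repelling line of $\rho(a_j)$. But $a_j$ and $a_{j+1}$ stabilize different boundary lines of one lifted pair of pants. Their images are non-commuting elements of a Schottky group, so they have no common fixed point. This proves (3.1).

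By (F2), choose $\psi_k\in\mathrm{Mod}(S)$ and $r_k>0$ with $r_k^{-1}\psi_k^{-1}\nu\to\lambda$. For each $c$, we have $r_k^{-1}i(\nu,\psi_kc)\to i(\lambda,c)>0$. There are countably many curves $c$. Hence $\rho_k=\rho\circ T^{n_k}\psi_k$ and $R_k=n_kr_k$ work if $n_k$ grows fast enough. ∎

### 3.3 Large systems

Marked $\mathfrak{sl}_2$-systems form a holomorphic vector bundle over Teichmüller space. Consider the map $(X,A)\mapsto(X,\varphi)$, where $\varphi=-\det A$. Its derivative along the fibre is $B\mapsto\operatorname{tr}(AB)$. This is onto if the entries of $A$ span a space $V$ with $V\cdot H^0(K_X)=H^0(K_X^2)$.

That equality holds for $V=H^0(K_X)$ in genus two. It also holds for a general three-dimensional $V$ on a non-hyperelliptic curve [Gi, Theorem 1.1]. So on a dense open set of systems, the map is a submersion and $\varphi$ has simple zeros.

Call a system in this open set *generic* if its foliation $\lambda=|\operatorname{Re}\sqrt\varphi|$ is strict and has no saddle connection. Saddle connections occur locally only on countably many real hyperplanes in period coordinates. By (F2) and (F3), strictness fails only on countably many closed nowhere dense sets. Generic systems are therefore dense, by Baire's theorem.

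Fix a generic system $(X_0,A_0)$, with foliation $\lambda$. Choose a holomorphic family $(X_u,A_u)$, for $u$ near $0\in\mathbb C^d$, that maps biholomorphically onto a neighbourhood of $(X_0,\varphi_0)$. Let $\rho_{R,u}\in\mathcal X$ be the character of the monodromy of $(X_u,RA_u)$. It is holomorphic in $u$.

Let $H$ be the anti-invariant rational first homology of the double cover defined by $\sqrt{\varphi_0}$. It has dimension $d$. A *period* is a function $u\mapsto\int_\delta\sqrt{\varphi_u}$ with $\delta\in H$. The periods of a basis of $H$ are local coordinates at $u=0$.

**Lemma 3.2.** *For every essential simple closed curve $c$ there is a period $Z_c$ with $\operatorname{Re}Z_c(0)=i(\lambda,c)$ such that, uniformly for $u$ near $0$,*
$$\log|\operatorname{tr}\rho_{R,u}(c)|=R\operatorname{Re}Z_c(u)+O(1)\qquad(R\to+\infty).$$

*Proof.* Represent $c$ by a geodesic of the flat metric $|\varphi_0|$. Its segments are transverse to $\lambda$, because $\lambda$ has no saddle connections and hence no closed leaves.

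At a zero, the three singular leaves bound three sectors of angle $\pi$. The geodesic makes angles at least $\pi$ on both sides, so it enters and leaves through different sectors. Push it off the zero across the leaf shared by these sectors. We obtain a smooth closed curve transverse to $\lambda$. Such a curve realizes $i(\lambda,c)$.

Along this curve, parametrized by $s\in\mathbb R/\mathbb Z$, the eigenvalues of $A_u$ are $\pm p_u(s)\,ds$. For $u$ near $0$, the function $\operatorname{Re}p_u$ has a positive lower bound. Put $Z_c(u)=\int_0^1p_u\,ds$.

In a periodic eigenframe the equation is $y'=(R\operatorname{diag}(p_u,-p_u)+B_u)y$, with $B_u$ bounded. While $|\xi|\le1$, the slope $\xi=y_2/y_1$ satisfies $\xi'=-2Rp_u\xi+O(1)$. For large $R$, the closed unit disc is thus forward invariant, and the return map has a fixed point in it.

The corresponding solution satisfies $y_1'/y_1=Rp_u+O(1)$. So the monodromy has an eigenvalue of modulus $\exp(R\operatorname{Re}Z_c(u)+O(1))$. The other eigenvalue is its inverse. ∎

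### 3.4 From equal growth to equality

**Proposition 3.3.** *Let $\rho$ be non-elementary, and let $\rho_k,R_k$ be given by Lemma 3.1 for the foliation $\lambda$ of $(X_0,A_0)$. There are $u_k\to0$ such that $\rho_{R_k,u_k}=\rho_k$ in $\mathcal X$ for all large $k$.*

*Proof.* Expand a nonzero $f\in\mathbb C[\mathcal X]$ in the basis $t_m$. By strictness, exactly one term has maximal degree. By Lemmas 3.1 and 3.2, this term exponentially dominates the others at $\rho_k$, and also at $\rho_{R_k,u}$ for $u$ near $0$. Hence there is a period $Z_f$ such that
$$\frac{\log|f(\rho_{R_k,u})|}{R_k}\to\operatorname{Re}Z_f(u),\qquad
\frac{\log|f(\rho_k)|}{R_k}\to\operatorname{Re}Z_f(0)=\deg_\lambda f.\tag{3.2}$$
The first limit is uniform on a neighbourhood of $0$ depending on $f$. Taking quotients extends (3.2) to all nonzero rational functions. We use only finitely many functions below, so one ball $U$ about $0$ serves for all of them.

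Apply (F4) to $v=-\deg_\lambda$, with $W$ affine. For some nonzero $f_0\in\mathbb C[\mathcal X]$, the set $\{f_0\ne0\}$ is identified with an open subset of $W$. By (3.2), it contains $\rho_k$ and all $\rho_{R_k,u}$, $u\in U$, for large $k$.

The algebra $\mathbb C[W]$ is generated by finitely many functions vanishing at $o$. These have negative degree. After shrinking $U$, (3.2) shows that $\rho_k$ and $\rho_{R_k,u}$ converge to $o$ in $W$, uniformly in $u$. The map $(z_1,\dots,z_d)$ is injective on a Euclidean neighbourhood of $o$. It therefore suffices to solve
$$z_j(\rho_{R_k,u})=z_j(\rho_k),\qquad j=1,\dots,d.$$

The numbers $\operatorname{Re}Z_{z_j}(0)=-v(z_j)$ are independent over $\mathbb Q$. The corresponding classes thus form a basis of $H$, and $Z=(Z_{z_1},\dots,Z_{z_d})$ has invertible derivative at $0$. Define holomorphic maps $F_k:U\to\mathbb C^d$ by
$$F_k(u)_j=\frac1{R_k}\log\frac{z_j(\rho_{R_k,u})}{z_j(\rho_k)},\qquad |\operatorname{Im}F_k(0)_j|\le\frac{\pi}{R_k}.$$
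By (3.2), $F_k(0)\to0$ and $\operatorname{Re}F_k\to\operatorname{Re}(Z-Z(0))$ uniformly. Since the maps are holomorphic, $F_k\to Z-Z(0)$ locally uniformly. The limit has a nondegenerate zero at $0$. So for large $k$, the map $F_k$ has a zero $u_k$, with $u_k\to0$. ∎

An irreducible representation is determined up to conjugacy by its character. After a change of marking, $(X_{u_k},R_kA_{u_k})$ therefore realizes $\rho$. Since generic systems are dense, this proves case 1 of Theorem A and the density statement. The determinants of the systems obtained have only simple zeros.

## 4. Reducible representations

The following lemma is used here and in Section 5.

**Lemma 4.1.** *Let $\theta_1,\dots,\theta_r\in\mathbb C\setminus\mathbb R$, and let $h_1,\dots,h_r$ be holomorphic near $0\in\mathbb C^r$. The equations*
$$\exp\big(\theta_j\tau_j+h_j(q)\big)=1,\qquad q=(e^{\tau_1},\dots,e^{\tau_r}),$$
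*have solutions $\tau\in\mathbb C^r$ with $q$ arbitrarily close to $0$.*

*Proof.* Since $\theta_j\notin\mathbb R$, we can choose integers $n_j$ making the real part of $\tau_j^0=(2\pi in_j-h_j(0))/\theta_j$ as negative as we wish. The map $\tau\mapsto\big((2\pi in_j-h_j(q))/\theta_j\big)_j$ then sends the closed unit polydisc about $\tau^0$ into itself. By Brouwer's theorem it has a fixed point. ∎

Let $\rho$ be upper triangular with non-unitary diagonal character $\chi$. It acts on $\mathbb C$ by affine maps. An element $a$ with $|\chi(a)|\ne1$ has a unique fixed point $x(a)\in\mathbb C$. The images of two such elements commute exactly when their fixed points agree. A real analogue of the next lemma appears in [GKW].

**Lemma 4.2.** *There is a pants decomposition with $|\chi|\ne1$ on every cuff such that, unless $\rho$ is diagonalizable, $\rho$ is non-abelian on every pair of pants.*

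*Proof.* Start with a decomposition whose cuffs are non-separating. Any two oriented boundary classes $a,b$ of a pair of pants are linearly independent in homology, because $a$, $b$ and $a+b$ are all primitive. The group $\mathrm{Sp}_{2g}(\mathbb Z)$ is Zariski dense in $\mathrm{Sp}_{2g}(\mathbb R)$. After applying a mapping class, we may thus assume that $\log|\chi|$ is nonzero on all these classes $a$ and $a-b$.

Suppose $\rho$ is abelian on every pair of pants. Then adjacent lifted pants have the same fixed point. So $\rho$ has a global fixed point and is diagonalizable.

Otherwise, suppose that a non-abelian pair of pants is adjacent to an abelian one. Gluing them along one common cuff gives a four-holed sphere. Take standard generators with $aba'b'=1$, where $\langle a,b\rangle$ is the non-abelian pants group and $\langle a',b'\rangle$ the abelian one.

Since $|\chi(a)|\ne|\chi(b)|$, we may assume that the simple curve $\delta=ba'$ has $|\chi(\delta)|\ne1$, replacing $(a,b)$ by $(aba^{-1},a)$ if necessary. We have $x(b)\ne x(ab)=x(a')$. So $x(\delta)$ differs from both $x(b)$ and $x(a')$.

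Twisting $n$ times along $\delta$ produces pants with groups
$$\langle a,\delta^nb\delta^{-n}\rangle,\qquad\langle\delta^na'\delta^{-n},b'\rangle.$$
The points $\delta^nx(b)$ are pairwise distinct, as are the points $\delta^nx(a')$. So $\rho$ is non-abelian on both groups for large $n$. The other pants and the homology classes of all cuffs are unchanged. Repeating this step proves the lemma. ∎

*Proof of Theorem A, case 2.* Pinch the cuffs of this decomposition to obtain a stable curve whose components are spheres with three nodes. At each node $e$, choose coordinates $z_e,w_e$ on disjoint discs of radius $2$ in the two branches. Let $X_q$ be the plumbing family given by $z_ew_e=q_e$. Removing the unit discs from the components leaves pairs of pants $P_v$ that do not depend on $q$.

Logarithms $\tau_e$ of the $q_e$ determine a marking $S\to X_q$. It is independent of $\tau$ on the pants. It sends a fixed arc across the collar of $e$ to the spiral $z_e=e^{s\tau_e}$, $0\le s\le1$, which joins $z_e=1$ to $w_e=1$.

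The bundle of holomorphic 1-forms extends over $q=0$ as the direct image of the relative dualizing sheaf. Residues identify its fibre at $0$ with the dual of the span of the cuffs in $H_1(S,\mathbb C)$. So each $\theta\in H^1(S,\mathbb C)$ gives a holomorphic family of forms $\omega_\theta$, with period $2\pi i\theta(c)$ on every oriented cuff $c$.

In the collar of $e$, write $\omega_\theta=\sum a_{kl}z_e^kw_e^l\,dz_e/z_e$, with coefficients holomorphic in the other plumbing parameters. Put
$$H_e=\sum_{k\ne l}\frac{a_{kl}}{k-l}z_e^kw_e^l.$$
Then $\omega_\theta=\theta_e\,dz_e/z_e+dH_e$ on $X_q$, where $\theta_e$ is the value of $\theta$ on the circle $|z_e|=1$. Thus
$$\int_{\text{spiral}}\omega_\theta=\theta_e\tau_e+H_e(q_e,1)-H_e(1,q_e).\tag{4.1}$$

Let $\mathcal V$ be the local system of $\rho$, and $\mathcal L$ its given rank one subsystem. Choose $\theta$ so that the holonomy of $\mathcal L$ is $e^{2\pi i\theta}$. Then $\theta_e\notin\mathbb R$ for all $e$. If $\rho$ is diagonalizable, put $\theta'=0$. Otherwise choose $\theta'$ so that it is not proportional to $\theta$ on any pair of pants. This is possible because two boundary classes are independent.

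Let $\mathcal V_q$ be the local system of solutions for
$$A_q=\begin{pmatrix}\omega_\theta&\omega_{\theta'}\\0&-\omega_\theta\end{pmatrix},$$
and let $\mathcal L_q$ be spanned by $(\exp\int\omega_\theta,\,0)$.

If $\rho$ is not diagonalizable, then $\mathcal V_0$ is non-abelian on each thrice-punctured sphere. Otherwise $\mathcal L_0$ would have a parallel complement there, spanned pointwise by $(k,1)$, with $dk=2k\omega_\theta+\omega_{\theta'}$. The singularities are regular, so $k$ is rational. It has no pole, because $2\theta_e\notin\mathbb Z$. So $k$ is constant, contrary to the choice of $\theta'$.

Consider a non-commuting pair of triangular matrices in $\mathrm{SL}_2(\mathbb C)$, the first with distinct eigenvalues. A triangular conjugation makes the first diagonal and the upper right entry of the second equal to $1$. It can be chosen locally holomorphically in parameters. Hence there are isomorphisms
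$$\Phi_v(q):(\mathcal V_q,\mathcal L_q)|_{P_v}\longrightarrow(\mathcal V,\mathcal L)|_{P_v}$$
of determinant one, holomorphic for $q$ near $0$. They clearly also exist in the diagonalizable case.

Extend these isomorphisms into the collars by parallel transport. On the collar of $e$, the two extensions differ by an automorphism of determinant one. It commutes with the cuff holonomy, which has distinct eigenvalues. It is therefore the identity as soon as it is the identity on $\mathcal L$.

By (4.1), this condition has the form $\exp(\theta_e\tau_e+h_e(q))=1$, with $h_e$ holomorphic near $0$. Lemma 4.1 solves all these equations simultaneously. The $\Phi_v$ then glue to an isomorphism $\mathcal V_q\cong\mathcal V$. This completes the proof of Theorem A. ∎

## 5. Systems of rank $n$

Fix integers $n,N\ge2$, and put $\alpha=1/N$ and $\zeta=e^{2\pi i\alpha}$. Let $m_1,\dots,m_n\in\mathbb C$ have partial sums $s_j=m_1+\dots+m_j$, with $s_0=0$. Assume that
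$$m_1\cdots m_n\ne0,\qquad s_n=1,\qquad s_1,\dots,s_{n-1}\notin\mathbb R.\tag{5.1}$$
For $1\le j\le n$, let $M_j\in\mathrm{GL}_n(\mathbb C)$ multiply the $j$-th coordinate by $\zeta$ and fix the others. With $\mathbf 1=(1,\dots,1)$, put
$$M_0(x)=x+(\zeta-1)\Big(\sum_jm_jx_j\Big)\mathbf 1,\qquad \Lambda=\langle M_0,M_1,\dots,M_n\rangle.$$

**Proposition 5.1.** *A subgroup of finite index in $\Lambda$ is the monodromy group of an $\mathfrak{sl}_n$-system. If $N=2$, the system can be chosen to preserve a constant nondegenerate quadratic form.*

### 5.1 A second-order equation

Choose $\sigma_0,\dots,\sigma_n\in\mathbb C$ with
$$\sin^2\pi\sigma_j=s_j\sin^2\pi\alpha,\qquad\sigma_0=0,\quad\sigma_n=-\alpha.$$
By (5.1), $\sigma_j\notin\mathbb R$ for $0<j<n$, and $\sigma_j\pm\sigma_{j-1}\notin\mathbb Z$ for $1\le j\le n$. Put $t_1=1$ and consider
$$\big(x(x-1)\phi'\big)'+V\phi=0,\qquad V=\alpha(1-\alpha)+\sum_{j=2}^n\frac{b_jt_j}{x-t_j}.\tag{E}$$

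**Lemma 5.2.** *There are nonzero $b_2,\dots,b_n$, points $t_2,\dots,t_n$, and an arc $J$ from $t_1$ through $t_2,\dots,t_{n-1}$ to $t_n$, along which $|x|$ strictly increases, with the following properties.*

(a) *On each annulus $|t_j|<|x|<|t_{j+1}|$, equation (E) has a nonzero solution equal to $x^{\sigma_j}$ times a single-valued function.*

(b) *Equation (E) has a nonzero solution holomorphic on a neighbourhood of $J$.*

*Proof.* Use parameters $q_j=t_j/t_{j+1}$ near $0$, and $b_j$ near
$$b_j^0=\sigma_{j-1}(\sigma_{j-1}+1)-\sigma_j(\sigma_j+1)\ne0.$$
Put $\vartheta=x\,d/dx$. For $\eta=\vartheta\phi/\phi$, equation (E) becomes
$$\vartheta\eta+\eta^2+\frac{\eta+V}{1-x^{-1}}=0.\tag{5.2}$$

*Solutions on an annulus.* On the $j$-th annulus set $z=t_j/x$ and $w=x/t_{j+1}$. Then $zw=q_j$ and $\vartheta=w\partial_w-z\partial_z$. Both $x^{-1}$ and $V$ are holomorphic near the origin in the variables $z$, $w$, $b-b^0$ and $(q_k)_{k\ne j}$. Their values at the origin are $0$ and $-\sigma_j(\sigma_j+1)$.

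For $\sigma\in\{\sigma_j,-1-\sigma_j\}$, substituting $\eta=\sigma+\xi$ in (5.2) gives
$$(\vartheta+2\sigma+1)\xi=\kappa_0+\kappa_1\xi-\xi^2,$$
where $\kappa_0,\kappa_1$ are holomorphic and vanish at the origin. The operator on the left multiplies each monomial by a number of modulus at least $2|\operatorname{Im}\sigma_j|>0$. Apply the contraction principle in the Banach algebra of absolutely convergent power series on a small polydisc. It gives a holomorphic solution $\xi$ vanishing at the origin.

Call the two resulting solutions $\eta^+$ and $\eta^-$. Separating the terms $z^kw^l$ with $k=l$ from the rest, write
$$\eta^\pm=\sigma_j^\pm(b,q)+\vartheta H^\pm,$$
with $\sigma_j^\pm$ and $H^\pm$ holomorphic. Then
$$\phi^\pm=z^{-\sigma_j^\pm}e^{H^\pm}\qquad\text{and}\qquad\tilde\phi^\pm=w^{\sigma_j^\pm}e^{H^\pm}$$
are two bases of solutions of (E). The Wronskian of (E) is a constant multiple of $1/(x(x-1))$. So $\sigma_j^++\sigma_j^-$ is an integer, and it equals $-1$ by continuity.

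At $q=0$, equation (5.2) gives
$$\sigma_j^+(\sigma_j^++1)=\sum_{k>j}b_k-\alpha(1-\alpha).$$
Thus $b\mapsto(\sigma_j^+(b,0))_{0<j<n}$ has invertible derivative at $b^0$. By the implicit function theorem, we can choose $b=b(q)$ holomorphically so that $\sigma_j^+\equiv\sigma_j$ for $0<j<n$. This gives (a).

*Matching.* In the coordinate $x/t_j$, equation (E) depends holomorphically on $q$, including at $q=0$, on compact subsets of $\mathbb C^*$. At $q=0$ its singular points are $0,1,\infty$. The monodromies at $0$ and $\infty$ have eigenvalues $e^{\pm2\pi i\sigma_{j-1}}$ and $e^{\pm2\pi i\sigma_j}$ respectively.

The exponents at $t_j$ are $0,0$ if $j=1$, and $0,1$ otherwise. Let $\phi_j$ be the Frobenius solution for the larger exponent, normalized in the coordinate $x/t_j$. It is holomorphic at $t_j$ and in $q$.

At $q=0$, the solution $\phi_j$ is not an eigenvector of the monodromy at $0$ or at $\infty$. Indeed, it is invariant around $1$, so it would otherwise be an eigenvector of both, with inverse eigenvalues. This contradicts $\sigma_j\pm\sigma_{j-1}\notin\mathbb Z$.

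Continue $\phi_j$ into the $j$-th annulus along positive $z$, and $\phi_{j+1}$ along positive $w$. Using real logarithms there, write
$$\phi_j=a^+\phi^++a^-\phi^-,\qquad\phi_{j+1}=\tilde a^+\tilde\phi^++\tilde a^-\tilde\phi^-.$$
The four coefficients can be computed at fixed small values of $z$ and $w$ respectively, so they are holomorphic in $q$. They are nonzero at $q=0$ by the preceding paragraph.

Let $q_j=e^{\tau_j}$. Along the spiral $z=e^{s\tau_j}$ from $t_j$ to $t_{j+1}$, we have $\log z+\log w=\tau_j$. So $\phi_j$ continues along it to a multiple of $\phi_{j+1}$ exactly when
$$e^{(2\sigma_j+1)\tau_j}\,\frac{\tilde a^+a^-}{\tilde a^-a^+}=1.$$
Lemma 4.1 solves these $n-1$ equations simultaneously. Taking $J$ to be the union of the spirals gives (b). ∎

### 5.2 The Euler transform

Fix the data of Lemma 5.2 and put $c_j=b_jt_j$. Consider the following equations for $(f,g_2,\dots,g_n)$:
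$$\begin{aligned}x(x-1)f'+(1-\alpha)(2x-1)f&=\textstyle\sum_{j=2}^ng_j,\\(x-t_j)g_j'+(1-\alpha)g_j&=-c_jf\qquad(2\le j\le n).\end{aligned}\tag{S}$$

**Lemma 5.3.** *In a suitable basis, the monodromy group of (S) on $\mathbb C\setminus\{0,t_1,\dots,t_n\}$ is $\Lambda$.*

*Proof.* Write $\partial=d/dx$ and $\Theta=\vartheta-\alpha$. With $u_j=-c_j\phi/(x-t_j)$, equation (E) reads
$$\big(\vartheta^2+\vartheta+\alpha(1-\alpha)-\partial\vartheta\big)\phi=\sum_j u_j.$$
If $f=\psi'$, the left side of the first equation of (S) equals
$$\big(\Theta^2+\Theta+\alpha(1-\alpha)-\partial\Theta\big)\psi.$$

Define the fractional integral $I$ based at $p$ termwise by
$$I(x-p)^\nu=\frac{\Gamma(\nu+1)}{\Gamma(\nu+1+\alpha)}(x-p)^{\nu+\alpha},\tag{5.3}$$
and put $\varepsilon=(x-p)^{\alpha-1}/\Gamma(\alpha)$. For $u$ holomorphic at $p$, a check on monomials gives
$$\partial Iu=I\partial u+u(p)\varepsilon,\qquad\Theta Iu=I\vartheta u+p\,u(p)\varepsilon.\tag{5.4}$$
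Also $\Theta\varepsilon=-\varepsilon+p\varepsilon'$. If $\phi$ solves (E), and $\phi$ and the $u_j$ are holomorphic at $p$, it follows that $f=\partial I\phi$ satisfies
$$\begin{aligned}x(x-1)f'+(1-\alpha)(2x-1)f&=\textstyle\sum_jIu_j+p(p-1)\big(\phi'(p)\varepsilon+\phi(p)\varepsilon'\big),\\ \big((x-t_j)\partial+1-\alpha\big)Iu_j&=-c_jf.\end{aligned}\tag{5.5}$$

*Monodromy around the $t_k$.* Let $\phi$ be the solution in Lemma 5.2(b), defined on a thin simply connected neighbourhood $D$ of $J$. Equation (E) forces $\phi(t_j)=0$ for $j\ge2$. So all the $u_j$ are holomorphic on $D$.

For $1\le k\le n$, take $p=t_k$ and put
$$f=\partial I\phi,\qquad g_j=Iu_j+\delta_{jk}\,t_k(t_k-1)\phi'(t_k)\,\varepsilon.$$
Note that $p(p-1)\phi(p)=0$ and $((x-p)\partial+1-\alpha)\varepsilon=0$. By (5.5), this defines a solution $F_k$ of (S). It is nonzero by (5.3).

We claim that $(x-t_k)^{1-\alpha}F_k$ is holomorphic on all of $D$. We have
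$$Iu(x)=\frac1{\Gamma(\alpha)}\int_p^xu(y)(x-y)^{\alpha-1}dy.$$
Let $\kappa$ map the unit disc conformally onto $D$, with $\kappa(0)=p$. Put $x=\kappa(\xi)$ and $y=\kappa(s\xi)$, $0\le s\le1$. The divided difference of $\kappa$ has no zero on the bidisc, so it has a holomorphic logarithm. Hence $Iu$ is $\xi^\alpha$ times a holomorphic function on the disc whenever $u$ is holomorphic on $D$. This proves the claim.

The $F_k$ are therefore eigenvectors for distinct characters of $\pi_1(D\setminus\{t_1,\dots,t_n\})$. They form a basis of solutions, and in this basis the monodromy around $t_j$ within $D$ is $M_j$.

*Monodromy around $0$.* The remaining generator is the loop around $0$ reached along the segment from $1$ to $0$. The residue of (S) at $0$ has rank one and trace $\alpha-1\notin\mathbb Z$. So this loop has monodromy $M=1+(\zeta-1)\Pi$, for a rank one projection $\Pi$. A circle in the $j$-th annulus has monodromy conjugate to $M\Delta_j$, where $\Delta_j=M_1\cdots M_j$.

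Now take the solution $\phi$ of Lemma 5.2(a) on that annulus. It and the associated functions $u_k$ have the form $\sum_{l\in\mathbb Z}a_lx^{\sigma_j+l}$. Apply (5.3) with $p=0$. Since $\sigma_j\notin\mathbb R$, the quotients of gamma functions are nonzero and bounded in $l$. So the transformed series converge. For these series, (5.4) and (5.5) hold without the terms involving $\varepsilon$.

We obtain a nonzero solution of (S) with multiplier $\mu=\zeta e^{2\pi i\sigma_j}$. Thus $\det(M\Delta_j-\mu)=0$. Since $|\mu|\ne1$, the matrix $\Delta_j-\mu$ is invertible. With $s=\Pi_{11}+\dots+\Pi_{jj}$, the determinant formula for a rank one perturbation gives
$$1+(\zeta-1)\Big(\frac{\zeta s}{\zeta-\mu}+\frac{1-s}{1-\mu}\Big)=0.$$
Solving for $s$, we find
$$s=\frac{(\zeta-\mu)^2}{\mu(\zeta-1)^2}=\frac{\sin^2\pi\sigma_j}{\sin^2\pi\alpha}=s_j.$$
Together with $\operatorname{tr}\Pi=1$, this shows that $\Pi_{kk}=m_k$ for all $k$. A rank one matrix with nonzero diagonal entries is determined by those entries up to diagonal conjugation. After rescaling the $F_k$, we therefore have $M=M_0$. ∎

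### 5.3 Removing the singularities

*Proof of Proposition 5.1.* Let $X\to\mathbb P^1$ be the compact Riemann surface of the function field generated by $x$, $(x(x-1))^{1/N}$ and $(x-t_j)^{1/N}$, $2\le j\le n$. The substitution
$$f=(x(x-1))^{\alpha-1}y_1,\qquad g_j=(x-t_j)^{\alpha-1}y_j$$
is single-valued on $X$. It turns (S) into
$$dy_1=\sum_{j=2}^n\omega_jy_j,\qquad dy_j=-c_j\omega_j'y_1,$$
where
$$\omega_j=\frac{dx}{(x(x-1))^{\alpha}(x-t_j)^{1-\alpha}},\qquad\omega_j'=\frac{dx}{(x(x-1))^{1-\alpha}(x-t_j)^{\alpha}}.$$
In a local coordinate at any point of $\mathbb P^1$, including $\infty$, these forms have exponent greater than $-1$. They are therefore holomorphic on $X$.

The coefficient matrix has zero diagonal, so we have an $\mathfrak{sl}_n$-system on $X$. Since $X\to\mathbb P^1$ is finite, Lemma 5.3 shows that its monodromy group has finite index in $\Lambda$. If $N=2$, then $\omega_j=\omega_j'$, and $y_1^2+\sum_{j\ge2}y_j^2/c_j$ is constant on solutions. ∎

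**Lemma 5.4.** *Let $\mathfrak h$ be the Lie algebra of the Zariski closure of $\Lambda$.*

(a) *If $N=3$ and $(1-\zeta^{\pm1})m_j\ne1$ for all $j$, then $\mathfrak h=\mathfrak{sl}_n$.*

(b) *If $N=2$ and $n\ge3$, then $\mathfrak h=\mathfrak{so}(Q)$, where $Q=\sum m_jx_j^2$.*

*Proof.* The matrix $M_0M_1$ has an eigenvalue off the unit circle, so $\mathfrak h\ne0$. Determinants in $\Lambda$ are $N$-th roots of unity, so $\mathfrak h\subset\mathfrak{sl}_n$.

(a) The group $\langle M_1,\dots,M_n\rangle$ acts on the matrix units $E_{ij}$, $i\ne j$, by distinct nontrivial characters. Hence $\mathfrak h$ is spanned by its diagonal elements and some of the $E_{ij}$.

By assumption, all entries of $M_0^{\pm1}$ are nonzero. In particular, $M_0$ cannot conjugate a nonscalar diagonal matrix to a diagonal matrix. So $\mathfrak h$ contains some $E_{ij}$. All entries of $M_0E_{ij}M_0^{-1}$ are nonzero. Thus $\mathfrak h$ contains every off-diagonal matrix unit.

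(b) Here $\Lambda\subset\mathrm O(Q)$, and $\mathfrak{so}(Q)\cong\bigwedge^2\mathbb C^n$. The sign changes act on the $e_i\wedge e_j$, $i<j$, by distinct characters. So $\mathfrak h$ is spanned by some of these. We have
$$M_0(e_i\wedge e_j)=e_i\wedge e_j-2m_i\,\mathbf 1\wedge e_j-2m_j\,e_i\wedge\mathbf 1.$$
Thus if $\mathfrak h$ contains $e_i\wedge e_j$, it contains every $e_k\wedge e_j$ and every $e_i\wedge e_k$. It therefore contains all basis elements. ∎

## 6. Holomorphic curves in quotients

*Proof of Corollary B.* (a) The quotient has fundamental group $\Gamma$ and trivial $\pi_2$. Homotopy classes of maps from $S$ therefore correspond to conjugacy classes of homomorphisms $\pi_1S\to\Gamma$. A class contains a holomorphic map exactly when its homomorphism is realizable.

All elements of a cocompact lattice are semisimple. So a reducible subgroup of $\Gamma$ is abelian and diagonalizable. By discreteness, it is non-unitary exactly when it is infinite. Theorem A now gives the stated criterion.

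An irreducible elementary subgroup of $\Gamma$ is finite or contains an element exchanging two lines, which has order four. Hence the criterion always holds if $\Gamma$ is torsion-free.

(b) The group $\pi_1S$ surjects onto a Schottky subgroup of rank two in $\Gamma$. Section 3 realizes this representation on a dense set of surfaces $X$, by systems whose determinant has simple zeros. Such a system $A$ vanishes nowhere, so the resulting map is an immersion.

The induced map from $X$ to the normalization of the image is then an unramified covering. Surfaces that are unramified covers of degree greater than one lie in finitely many proper subvarieties of $\mathcal M_g$. Discarding them leaves a dense set. ∎

For the standard facts about arithmetic groups used below, see [Ma, Mo].

*Proof of Theorem C(a).* Let $\epsilon\in\mathbb C$ be a non-real root of $x^3+x-1$, and put $k=\mathbb Q(\epsilon)$. This cubic field has one complex place and one real place. At the real place, $\epsilon$ maps into $(0,1)$.

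Put $s_j=\epsilon^{\,n-j}$ for $1\le j\le n$, and $m_j=s_j-s_{j-1}$, with $s_0=0$. The $m_j$ are algebraic integers that are positive at the real place. We have $k\cap\mathbb R=\mathbb Q$, and no positive power of $\epsilon$ is rational. So (5.1) holds.

Take $N=3$. Let $L=k(\zeta)\subset\mathbb C$, and let $*$ be the nontrivial automorphism of $L/k$. Define
$$h(x,y)=\sum_jm_jx_jy_j^*,\qquad\Gamma=\mathrm{SU}(h)\cap\mathrm{SL}_n(\mathcal O_L).$$
The $k$-group $\mathrm{SU}(h)$ becomes the compact group $\mathrm{SU}(n)$ at the real place, and $\mathrm{SL}_n(\mathbb C)$ at the complex place. By the Borel–Harish-Chandra theorem and Godement's criterion, $\Gamma$ is a cocompact lattice in $\mathrm{SL}_n(\mathbb C)$.

The matrices $M_1,\dots,M_n$ are integral and preserve $h$. So does $M_0$, since $M_0x=x+(\zeta-1)h(x,\mathbf 1)\mathbf 1$ and $h(\mathbf 1,\mathbf 1)=1$. The system of Proposition 5.1 therefore has monodromy in $\Gamma$. Since $\zeta\notin k$, Lemma 5.4(a) shows that this monodromy is Zariski dense. Its fundamental solution, scaled to have determinant one, gives the required map. ∎

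*Proof of Theorem C(b).* The group $\mathrm{SO}_n(\mathbb C)$ is simple and adjoint, of real rank at least two. By Margulis' theorem, $\Gamma$ is arithmetic. For odd $n$, every form of $\mathrm{SO}_n$ over a number field comes from a quadratic form. So there are a number field $k\subset\mathbb C$ and a form
$$Q_0=\sum a_jx_j^2,\qquad a_j\in k^*,\quad a_1=1,$$
with the following property. Under an isomorphism of complex groups $G\cong\mathrm{SO}(Q_0,\mathbb C)$, the lattice $\Gamma$ is commensurable with $\Gamma_0=\mathrm{SO}(Q_0)\cap\mathrm{GL}_n(\mathcal O_k)$.

For $\gamma\in G$, put $v=\gamma e_1$ and $m_j=a_jv_j^2$. Then $\sum m_j=1$. The other conditions in (5.1) say that a certain real polynomial in the entries of $\gamma$ is nonzero. This polynomial is not identically zero on $G$, because $G$ is transitive on the quadric $Q_0=1$. By Borel's density theorem, applied to $G$ as a real algebraic group, some $\gamma\in\Gamma_0$ satisfies (5.1).

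Take $N=2$. In the coordinates $x_j/v_j$, the form $Q_0$ becomes $Q$ and the vector $v$ becomes $\mathbf 1$. The group $\Lambda$ is generated by the sign changes and by the reflection $M_0=\gamma M_1\gamma^{-1}$. In the original coordinates it therefore lies in $\mathrm O(Q_0)\cap\mathrm{GL}_n(\mathcal O_k)$.

Proposition 5.1 and Lemma 5.4(b) give a system with a fundamental solution $Y$ whose monodromy group lies in $\Gamma_0$ and is Zariski dense in $G$. Pull back by $Y$ the quadratic form preserved by the system. The result is a constant nondegenerate form invariant under the monodromy. It is thus invariant under $G$, and so is a multiple of $Q$.

Consequently, for any base point $x_0$, the map $Y(x_0)^{-1}Y$ takes values in $G$ and has the same monodromy. On a finite unramified cover of $X$, the monodromy lies in $\Gamma$ and remains Zariski dense. This gives the required map to $G/\Gamma$. ∎
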